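\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\NE}{\mathrm{NE}}
\newcommand{\longthmtitle}[1]{\mbox{}{\bf \textit{(#1).}}}
\allowdisplaybreaks

\title[Smoothed complexity of Nash equilibria]{Product empirical
distributions and the smoothed complexity of Nash equilibria}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Computing a Nash equilibrium remains hard when every payoff entry is randomly
perturbed. This paper shows that independent noise on the actions has a very
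different effect. We add a Gumbel bonus of scale $\tau$ to each action of an
arbitrary game with $n$ players, $m$ actions per player, and payoffs in $[0,1]$.
We prove that the expected number of equilibria is at most
$\exp(O(n\tau^{-2}\log(2/\tau)))$ for every $m$, and that this exponent is sharp
up to the logarithm. For two players, complementary pivoting finds an exact
equilibrium within $\exp(O(\tau^{-2}\log(2/\tau)))$ expected steps. This is
quasi-polynomial in $m$ even when the noise is confined to an arbitrarily small
constant range. As a worst-case consequence, an $\eps$-well-supported
equilibrium of any game with $N=nm^n$ payoff entries is found in expected time
$N^{O(\eps^{-2}\log m\log\log 4m)}$, with an exponent that does not depend on
the number of players. The proofs use product empirical distributions to predict
the support of an equilibrium one action at a time.
\end{abstract}

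\section{Introduction}

Strategic interaction is present throughout economics, engineering, and machine
learning, and its standard solution concept is the Nash equilibrium. Equilibria
exist in every finite game \cite{Nash}, but finding one is PPAD-hard, already
for two players \cite{DGP,CDT}. The classical algorithms follow a path by
complementary pivoting \cite{LH,Lemke}, and this path can be exponentially long
\cite{SvS}. It is therefore important to know which relaxations make the
problem easier. The two main ones are to perturb the game and to accept an
approximate equilibrium.

Smoothed analysis measures the cost of an algorithm on a random perturbation of
a worst-case input, and it explains the efficiency of pivoting in linear
programming \cite{ST}. For games, the picture has been largely negative. Fully
random bimatrix games have equilibria of small support \cite{BVV}. However, a
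smoothed bound that is polynomial in the number of actions and in the inverse
noise level would give randomized polynomial algorithms for PPAD \cite{CDT}.
Independent noise on the payoff entries leaves the problem PPAD-hard even at a
constant magnitude \cite{BBHR}. A different model gives each action a random
bonus. Such perturbations underlie random utility theory \cite{McF}, the
structure theorem of Kohlberg and Mertens \cite{KM}, and the homotopy method of
Govindan and Wilson \cite{GW}. The work closest to ours is that of Attias, Dagan,
Daskalakis, Yao, and Zampetakis \cite{ADDYZ}, who give a smoothed analysis of
homotopy methods that covers this model. They assume only a bound on the density
of the noise, and guarantees of this kind grow exponentially with the dimension
$nm$ of the strategy space.

For approximate equilibria, the best general algorithms search exhaustively
over empirical strategies. Lipton, Markakis, and Mehta \cite{LMM} obtain the
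time $m^{O(\eps^{-2}\log m)}$ for two players. For constant $\eps$, Babichenko,
Barman, and Peretz \cite{BBP} obtain
\begin{align}\label{eq:BBP}
\min\{m^{nk},k^{nm}\},\qquad k=O(\log m+\log n).
\end{align}
Arieli and Babichenko \cite{AB} remove the dependence of $k$ on $n$ when a small
fraction of the players may be far from a best response, and leave the standard
notion open. Sparse approximations also exist when the deviations of the players
are restricted to smooth distributions \cite{DGHS}. Under an exponential-time
hypothesis for PPAD, two players require time $m^{\log^{1-o(1)}m}$ \cite{Rub};
see \cite{Gol} for a recent fine-grained study. We do not rely on any such
hypothesis.

To our knowledge, two questions have remained open. Does pivoting have a
smoothed complexity that is subexponential in the number of actions, under small
noise and for every game? And can the number of players be removed from the
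exponent in \eqref{eq:BBP} while keeping it polylogarithmic in $m$? This paper
answers both affirmatively. Our approach resembles the way in which Chaouach,
Oomen, and Boskos \cite{COB} avoid the curse of dimensionality in
distributionally robust optimization. They estimate a product distribution by
the product of its empirical marginals, and they give each component its own
error budget, so that the confidence levels multiply. A mixed profile is a
product distribution, and both devices have counterparts here. The product empirical
distribution predicts the payoffs of all players at an accuracy that is free of
$n$ and $m$. Separate budgets let us pay a constant factor per player instead of
taking a union bound over the players.

Our first contribution is a bound on the number and the supports of the
equilibria of a game with Gumbel bonuses (Theorem~\ref{thm:count}). The bound on
their number is sharp up to a logarithm in the exponent
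(Proposition~\ref{prop:lower}). Our second contribution is a smoothed bound for
complementary pivoting that does not grow with $m$ (Theorem~\ref{thm:pivot}). It
yields a pivoting algorithm that nearly matches \cite{LMM} on every bimatrix game
(Corollary~\ref{cor:pivot}). Our third contribution is a worst-case algorithm
whose exponent is independent of the number of players (Theorem~\ref{thm:many}).
Bounds exponential in $nm$ are already polynomial in the size of the game when
$m$ is bounded, so all three contributions concern a growing number of actions.

Several tools are borrowed. Counting equilibria by an integral of Kac--Rice type
goes back to the work of McLennan and Berg on random games \cite{McL,MB}. The
concentration of product empirical distributions appears in \cite{BBP,DHP}. Our
prediction scheme resembles stochastic fictitious play \cite{FK}, and its
analysis follows the pattern of redundancy bounds in sequential coding \cite{KT}.

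The paper is organized as follows. Section~\ref{sec:prelim} fixes the notation
and Section~\ref{sec:problem} formulates the problem. Section~\ref{sec:count}
bounds the number of equilibria by an integral, which is estimated in
Section~\ref{sec:predict}. The algorithms are given in Section~\ref{sec:alg},
and Section~\ref{sec:example} contains an example with many equilibria.

\section{Preliminaries and notation}\label{sec:prelim}

We write $[m]:=\{1,\ldots,m\}$, and $\log$ is the natural logarithm. The
probability simplex in $\R^m$ is $\Delta$, and $\delta_a\in\Delta$ is the point
mass at $a$. A \emph{pattern} is a tuple $S=(S_1,\ldots,S_n)$ of nonempty subsets
of $[m]$. We put $r_i:=|S_i|$ and $|S|:=\sum_ir_i$, and we identify $S$ with the
set of pairs $(i,a)$ such that $a\in S_i$. The supports of a profile
$x\in\Delta^n$ form the pattern $S(x)$, and $\Delta_S:=\{x:S(x)=S\}$. Integrals
over a simplex refer to Lebesgue measure in all coordinates but one, and a
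single point has mass one. A function $h:[m]^n\to\R$ is extended to profiles by
$h(x):=\E_{a\sim x_1\otimes\cdots\otimes x_n}h(a)$.

\textit{Probability theory:} The Dirichlet distribution $\mathcal D_r$ on
probability vectors $W\in\R^r$ has density $c_r^{-1}\prod_lW_l^{-1/2}$, where
$c_r:=\pi^{r/2}/\Gamma(r/2)$. We use the area formula
\cite[Theorem 3.2.5]{Fed}: for a $C^1$ map $\Psi:\R^d\to\R^d$, a Borel set $Y$,
and a Borel function $\varphi\ge0$,
\begin{align}\label{eq:area}
\int_{\R^d}\varphi(z)\,\#\big(Y\cap\Psi^{-1}(z)\big)\,dz
=\int_Y\varphi(\Psi(y))\,|\det D\Psi(y)|\,dy.
\end{align}
Given $x\in\Delta^n$, draw $t$ samples from each $x_j$, all independently, and
let $x_j^{(t)}$ be the empirical distribution of the samples from $x_j$. The
profile $x^{(t)}$ represents the \emph{product empirical distribution}. The next
bound does not depend on $n$ or $m$. It is essentially known \cite{BBP,DHP}, and
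we prove it in Appendix~\ref{app}.

\begin{lemma}\label{lem:conc}
\longthmtitle{Concentration of product empirical distributions}
For every $h:[m]^n\to[0,1]$ and $\eta\in\R$,
\begin{align*}
\E\,h(x^{(t)})=h(x),\qquad
\E\exp\big(\eta(h(x^{(t)})-h(x))\big)\le\exp\Big(\frac{\eta^2}{8t}\Big).
\end{align*}
In particular, $\Prob(|h(x^{(t)})-h(x)|>s)\le2e^{-2ts^2}$ for all $s>0$.
\end{lemma}

\section{Problem formulation}\label{sec:problem}

A game $U$ consists of payoff functions $U_i:[m]^n\to[0,1]$, $i\in[n]$, where
$n,m\ge2$. It has $N:=nm^n$ entries. We denote by $u_{ia}(x)$ the expected payoff
of player $i$ when she plays $a$ and the others follow $x$. This quantity does
not depend on $x_i$. A profile $x$ is an \emph{$\eps$-well-supported equilibrium}
if
\begin{align*}
x_{ia}>0\quad\Longrightarrow\quad u_{ia}(x)\ge\max_bu_{ib}(x)-\eps
\qquad\text{for all } i,a.
\end{align*}
These profiles form a closed set $\mathcal E_\eps$, and each of them is also an
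$\eps$-Nash equilibrium. For $\eps=0$ we obtain the set $\NE(U)$ of Nash
equilibria. Throughout, $\eps\in(0,1]$.

\subsection{Perturbed games}

For $z\in\R^{n\times m}$, the game $U+z$ has the payoffs $U_i(a)+z_{ia_i}$. The
game $U$ is arbitrary, and it is fixed before $z$ is drawn.

\begin{assumption}\label{ass}
\longthmtitle{Independent action bonuses}
The variables $z_{ia}$ are independent, with the Gumbel distribution function
$F(t):=\exp(-e^{-t/\tau})$ for some $\tau\in(0,1]$.
\end{assumption}

\noindent\textbf{Problem formulation.} Under Assumption~\ref{ass}, we seek to
bound the number of equilibria of $U+z$, and the cost of finding one, by
quantities that are not exponential in $m$. We then seek to transfer these
bounds to the approximate equilibria of $U$.

\subsection{Perturbation hyperrectangles}

In analogy with the ambiguity sets of \cite{COB}, we give every player her own
budget and consider the product set
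\begin{align*}
\mathcal H_\eps:=\big\{z:\max_az_{ia}-\min_az_{ia}\le\eps
\text{ for all } i\in[n]\big\}.
\end{align*}
The following lemma, proved in Appendix~\ref{app}, links the two parts of the
problem.

\begin{lemma}\label{lem:rect}
\longthmtitle{Probabilistic guarantee for the hyperrectangle}
If $z\in\mathcal H_\eps$, then $\NE(U+z)\subset\mathcal E_\eps$. If
Assumption~\ref{ass} holds with $\tau\le\eps/(2\log 4m)$, then
$\Prob(z\in\mathcal H_\eps)\ge2^{-n}$.
\end{lemma}

The scale of main interest is thus $\tau$ of order $\eps/\log m$. At this scale
the bonuses stay within a range $\eps$, and in general they do not make any
action dominated. Our bounds are expressed through
\begin{align}\label{eq:L}
\kappa:=1+\min\{\lceil\log_2m\rceil,\tau^{-1}\},\qquad
\Lambda:=1+\log\kappa,\qquad L:=700\,\Lambda\,\tau^{-2}.
\end{align}
Note that both $\Lambda=O(\log(2/\tau))$ and $\Lambda=O(\log\log4m)$.

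\section{Number and support of the perturbed equilibria}\label{sec:count}

In this section, we show that the perturbed game has few equilibria and that all
of them are sparse.

\begin{thm}\label{thm:count}
\longthmtitle{Equilibria of perturbed games}
Under Assumption~\ref{ass}, every game $U$ satisfies
\begin{align*}
\E\sum_{x\in\NE(U+z)}e^{|S(x)|}\le e^{nL}.
\end{align*}
Hence, for $\delta\in(0,1)$, with probability at least $1-\delta$ every
equilibrium of $U+z$ uses at most $nL+\log(1/\delta)$ actions in total.
\end{thm}

To prove the theorem, we bound its left-hand side by an integral. Define the
logit probabilities
\begin{align*}
p_{ia}(x):=\frac{e^{u_{ia}(x)/\tau}}{\sum_be^{u_{ib}(x)/\tau}}
\end{align*}
and, for Borel sets $A\subset\Delta^n$, the measure
\begin{align}\label{eq:mu}
\mu_U(A):=\sum_Se^{|S|}\int_{A\cap\Delta_S}\prod_{i=1}^n
\Big(\tau^{1-r_i}(r_i-1)!\prod_{a\in S_i}\frac{p_{ia}(x)}{\sqrt{x_{ia}}}\Big)dx.
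\end{align}
With a view to pivoting, we also consider the games $\lambda U+z$. A
\emph{breakpoint} is a pair $(x,\lambda)$ with $\lambda\in(0,1)$ and
$x\in\NE(\lambda U+z)$, at which some player has a best response outside her
support.

\begin{prop}\label{prop:rice}
\longthmtitle{Counting by integration}
Under Assumption~\ref{ass}, the following hold.

\noindent(i) For every Borel set $A\subset\Delta^n$,
$\;\E\sum_{x\in\NE(U+z)\cap A}e^{|S(x)|}\le\mu_U(A)$.

\noindent(ii) The expected number of breakpoints is at most
$\tau^{-1}\int_0^1\mu_{\lambda U}(\Delta^n)\,d\lambda$.
\end{prop}

The two parts are treated together. Fix a pattern $S$. In case (i), let $B:=S$,
$\lambda:=1$, and $\xi:=x\in\Delta_S$. In case (ii), let $B$ arise from $S$ by
adding one pair $(i,b)\notin S$, and let
$\xi:=(x,\lambda)\in\Delta_S\times(0,1)$. In both cases $\xi$ has $|B|-n$ free
coordinates. Choose $a_j\in S_j$ for each $j$, and let $J_B(\xi)$ be the absolute
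Jacobian determinant of the map
\begin{align}\label{eq:map}
\xi\longmapsto\big(\lambda u_{ja}(x)-\lambda u_{ja_j}(x)\big)_{j\in[n],\;
a\in B_j\setminus\{a_j\}}.
\end{align}
An empty determinant equals one. The next lemma relies on the independence of
the players, and its proof is given in Appendix~\ref{app}.

\begin{lemma}\label{lem:jac}
\longthmtitle{Jacobian bound}
In case (i), $J_B(\xi)\le\prod_{(j,a)\in S}x_{ja}^{-1/2}$. In case (ii),
$J_B(\xi)\le2^{|S|/2}\prod_{(j,a)\in S}x_{ja}^{-1/2}$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:rice}]
Call $\xi$ a \emph{$B$-point} if, for every $j$, all actions in $B_j$ are best
responses to $x$ in $\lambda U+z$. This holds if and only if
\begin{align}\label{eq:Psi}
z_{ja}=\theta_j-\lambda u_{ja}(x)-w_{ja}\qquad\text{for all } j,a,
\end{align}
for some $\theta\in\R^n$ and some $w\ge0$ that vanishes on $B$. The pair
$(\theta,w)$ is then unique. The right-hand side of \eqref{eq:Psi} is a polynomial
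map $\Psi$ of $(|B|-n)+n+(nm-|B|)=nm$ variables. Expand $\det D\Psi$ along the
columns of $w$, and then subtract the row $(j,a_j)$ from the other rows of player
$j$ to eliminate $\theta$. This gives $|\det D\Psi|=J_B(\xi)$.

We apply \eqref{eq:area} with $\varphi$ equal to the density of $z$, and
integrate over $w$ and $\theta$. These integrals factor over the players. With
$v_a:=\lambda u_{ja}(x)$ and $\rho:=|B_j|$, player $j$ contributes
\begin{align*}
\int_\R\prod_{a\in B_j}F'(\theta-v_a)\prod_{b\notin B_j}F(\theta-v_b)\,d\theta
&=\tau^{-\rho}\prod_{a\in B_j}e^{v_a/\tau}\int_\R e^{-\rho\theta/\tau}
\exp\Big(-e^{-\theta/\tau}\sum_be^{v_b/\tau}\Big)d\theta\\
&=\tau^{1-\rho}(\rho-1)!\prod_{a\in B_j}p^\lambda_{ja}(x).
\end{align*}
Here $p^\lambda$ denotes the logit probabilities of $\lambda U$, and we
substituted $y=e^{-\theta/\tau}\sum_be^{v_b/\tau}$. Thus, for every Borel set $Y$
of values of $\xi$,
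\begin{align}\label{eq:exact}
\E\,\#\{B\text{-points in }Y\}=\int_YJ_B(\xi)\prod_{j=1}^n
\Big(\tau^{1-|B_j|}(|B_j|-1)!\prod_{a\in B_j}p^\lambda_{ja}(x)\Big)d\xi.
\end{align}
In case (i), the $B$-points are the equilibria with pattern $S$. Applying
Lemma~\ref{lem:jac}, multiplying by $e^{|S|}$, and summing over $S$ gives the
first claim.

In case (ii), every breakpoint is a $B$-point for some $S$ and $(i,b)$. Passing
from $S$ to $B$ multiplies the product in \eqref{eq:exact} by
$r_i\,p^\lambda_{ib}(x)/\tau$. The sum of these factors over $(i,b)\notin S$ is at
most $|S|/\tau$. The second claim follows from Lemma~\ref{lem:jac} and the
inequality $s\,2^{s/2}\le e^s$ for $s\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Theorem~\ref{thm:dom} below gives $\mu_U(\Delta^n)\le e^{nL}$. The first claim
then follows from Proposition~\ref{prop:rice}(i), and the second from Markov's
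inequality.
\end{proof}

\section{Prediction with product empirical distributions}\label{sec:predict}

If the numbers $p_{ia}(x)$ in \eqref{eq:mu} were constant, the sum of their
products over the supports would be controlled by $\sum_ap_{ia}=1$. The
difficulty is that they depend on the supports themselves, and the trivial bound
$p_{ia}\le1$ loses a factor $m$ for each action. We remove this circularity by
revealing the actions gradually and predicting each new one from the product
empirical distribution of the earlier ones.

Let $T:=\lceil\tau^{-2}\rceil$ and $k:=\lceil\tau^{-2}/\kappa\rceil$, so that
$1\le k\le T$. Fix measurable rules $q_i:\Delta^n\to\Delta$ with
$q_{ia}(y)\ge p_{ia}(y)/2$. The factor two allows for finite precision. Consider
the following \emph{sampler}.

\begin{enumerate}
\item[(S1)] Independently for each player $i$, draw a number of slots $r_i\ge1$
with $\Prob(r_i=r)=2^{-r}$, weights $W_i\sim\mathcal D_{r_i}$, and slot indices
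$I_{i1},\ldots,I_{iT}\in[r_i]$ that are i.i.d.\ with law $W_i$.
\item[(S2)] In round $t=1,\ldots,T$, each player $i$ whose slot $l=I_{it}$ is
still empty fills it with an action $a_{il}$. The action is uniform on $[m]$ if
$t\le k$, and it is drawn from $q_i(x^{(t-1)})$ otherwise. Here
\begin{align}\label{eq:xt}
x_j^{(t)}:=\frac1t\sum_{t'=1}^t\delta_{a_{j,I_{jt'}}},\qquad j\in[n].
\end{align}
\item[(S3)] Each remaining empty slot of player $i$ is filled by an independent
draw from $q_i(x^{(T)})$. The output is the profile $x=x(W,a)$ with
$x_i:=\sum_lW_{il}\delta_{a_{il}}$.
\end{enumerate}
We denote the law of the output by $\nu_U$.

\begin{thm}\label{thm:dom}
\longthmtitle{Domination by the sampler}
For every game $U$ and every Borel set $A\subset\Delta^n$, it holds that
$\mu_U(A)\le e^{nL}\nu_U(A)$.
\end{thm}

The main step is the following pointwise estimate. Let $Q(a\,|\,r,W)$ be the
conditional probability, given $r$ and $W$, that the sampler fills the slots with
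the array $a=(a_{il})$.

\begin{lemma}\label{lem:predict}
\longthmtitle{Cost of prediction}
For all $r$, $W$, and $a$, with $x=x(W,a)$,
\begin{align*}
\prod_{i=1}^n\prod_{l=1}^{r_i}p_{i,a_{il}}(x)\le
\exp\Big(4n\Lambda\tau^{-2}+\sum_{i=1}^nr_i\Big)\,Q(a\,|\,r,W).
\end{align*}
\end{lemma}

\begin{proof}
Fix $r$, $W$, and $a$, and let $\E_I$ denote expectation over the indices in
(S1). The actions $a_{j,I_{jt}}$ are then independent with laws $x_j$. Hence
\eqref{eq:xt} is a product empirical distribution of $x$, as in
Lemma~\ref{lem:conc}.

Let $t_{il}$ be the first round in which slot $l$ of player $i$ is selected, with
$t_{il}:=T+1$ if there is none. Put $\pi_{il}:=1/m$ if $t_{il}\le k$, and
$\pi_{il}:=q_{i,a_{il}}(x^{(t_{il}-1)})$ otherwise. The profile $x^{(t)}$ involves
only slots that are filled by round $t$. The chain rule therefore gives
$Q(a\,|\,r,W)=\E_I\prod_{i,l}\pi_{il}$, and by Jensen's inequality,
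\begin{align}\label{eq:jensen}
\log\frac{\prod_{i,l}p_{i,a_{il}}(x)}{Q(a\,|\,r,W)}\le
\sum_{i=1}^n\E_I\sum_{l=1}^{r_i}\log\frac{p_{i,a_{il}}(x)}{\pi_{il}}.
\end{align}

Fix $i$ and condition on her own indices $I_{i1},\ldots,I_{iT}$. This determines
the times $t_{il}$. It does not change the law of $p_i(x^{(t)})$, which depends
only on the indices of the other players.

If $t_{il}\le k$, the summand in \eqref{eq:jensen} is at most $\kappa$, because
$p_{ia}\le\min\{1,e^{1/\tau}/m\}$. For the other slots, let
$d_b:=u_{ib}(x^{(t)})-u_{ib}(x)$. For every action $c$, Lemma~\ref{lem:conc} and
Jensen's inequality yield
\begin{align*}
\E_I\log\frac{p_{ic}(x)}{p_{ic}(x^{(t)})}
=-\frac{\E_I\,d_c}{\tau}+\E_I\log\sum_bp_{ib}(x)e^{d_b/\tau}
\le\log\sum_bp_{ib}(x)\,\E_I\,e^{d_b/\tau}\le\frac1{8t\tau^2}.
\end{align*}
So a slot with $t_{il}=t+1>k$ contributes at most $\log2+1/(8t\tau^2)$.

Player $i$ fills at most one slot in each round, and at most $r_i$ slots in (S3).
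Since $T\tau^2\ge1$, her total contribution is at most
\begin{align*}
k\kappa+\frac1{8\tau^2}\sum_{t=k}^{T-1}\frac1t+r_i\Big(\log2+\frac18\Big).
\end{align*}
The first term is at most $\tau^{-2}+\kappa\le3\tau^{-2}$. The sum over $t$ is at
most $1+\log\kappa=\Lambda$, because $T-1<\tau^{-2}\le k\kappa$. The last term is
at most $r_i$. The total is thus at most $4\Lambda\tau^{-2}+r_i$, and summing over
$i$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dom}]
In \eqref{eq:mu}, replace the sum over the sets $S_i$ of size $r_i$ by $1/r_i!$
times the sum over lists of $r_i$ distinct actions. The integral against
$\prod_ax_{ia}^{-1/2}$ equals $c_{r_i}$ times an expectation over
$W_i\sim\mathcal D_{r_i}$. Allowing repeated actions and arbitrary $r_i\ge1$ only
adds nonnegative terms. With $x=x(W,a)$, we get
\begin{align*}
\mu_U(A)&\le\sum_r\prod_{i=1}^n\frac{e^{r_i}\tau^{1-r_i}c_{r_i}}{r_i}\;
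\E_W\sum_a\mathbf 1_A(x)\prod_{i,l}p_{i,a_{il}}(x)\\
&\le e^{4n\Lambda\tau^{-2}}\sum_r\prod_{i=1}^n
\frac{e^{2r_i}\tau^{1-r_i}c_{r_i}}{r_i}\;\nu_U(A\,|\,r),
\end{align*}
where the second step is Lemma~\ref{lem:predict}. Let
$\gamma:=2e^2\sqrt\pi/\tau$. For every integer $s\ge1$,
\begin{align*}
\frac{e^{2s}\tau^{1-s}c_s}{s}=2^{-s}\,\frac{\tau\gamma^s}{2\,\Gamma(s/2+1)}
\le2^{-s}e^{\gamma^2},
\end{align*}
since $\Gamma(s/2+1)\ge\int_{\gamma^2}^\infty t^{s/2}e^{-t}dt\ge
\gamma^se^{-\gamma^2}$. The factors $2^{-r_i}$ are the probabilities in (S1), so
$\mu_U(A)\le\exp(n(4\Lambda\tau^{-2}+\gamma^2))\,\nu_U(A)$. Finally,
$\gamma^2=4\pi e^4\tau^{-2}<687\tau^{-2}$ and $\Lambda\ge1$, which gives the
claim.
\end{proof}

\section{Algorithms}\label{sec:alg}

In this section, we first compute exact equilibria of perturbed bimatrix games.
We then compute approximate equilibria of arbitrary games with any number of
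players.

\subsection{Complementary pivoting for two players}

Let $n=2$. As is usual in smoothed analysis, in this subsection we count
arithmetic operations on real numbers. The \emph{pivoting method} follows the
equilibria of $\lambda U+z$ from $\lambda$ near $0$ to $\lambda=1$, as in
\cite{Lemke,GW}. Each $u_{ia}$ is linear in the strategy of the other player. In
the variables $y:=\lambda x$, these equilibria are therefore the solutions of
\begin{align}\label{eq:lcp}
\begin{aligned}
&w_{ia}:=\theta_i-z_{ia}-u_{ia}(y)\ge0,\qquad y_{ia}\ge0,\qquad
y_{ia}w_{ia}=0,\\
&\textstyle\sum_ay_{1a}=\sum_ay_{2a}=\lambda,\qquad0<\lambda\le1.
\end{aligned}
\end{align}
A \emph{pivot} is a change from one line segment of solutions to the next. It
requires a linear system of order $O(m)$ and a ratio test, so it takes $O(m^3)$
operations.

\begin{thm}\label{thm:pivot}
\longthmtitle{Smoothed complexity of pivoting}
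Let $U$ be any bimatrix game and let Assumption~\ref{ass} hold. Almost surely,
the pivoting method is well defined and returns an exact equilibrium of $U+z$.
Its expected number of pivots is at most
\begin{align*}
\tau^{-1}e^{2L}=\exp\big(O(\tau^{-2}\log(2/\tau))\big).
\end{align*}
\end{thm}

\begin{proof}
For a pattern $S$, let $V_S$ be the linear space of all $(y,\theta,\lambda)$ such
that $y$ vanishes outside $S$ and $\sum_ay_{1a}=\sum_ay_{2a}=\lambda$. Its
dimension is $|S|+1$. For $B\supset S$, consider the linear map
\begin{align*}
G_{S,B}:V_S\to\R^B,\qquad
(y,\theta,\lambda)\mapsto(\theta_i-u_{ia}(y))_{(i,a)\in B}.
\end{align*}
Since $z$ has a density, the following holds almost surely for all $S$ and $B$:
if $z_B$ lies in the range of $G_{S,B}$, then this map is onto, and the same is
true for its restriction to $\{\lambda=1\}$. Also, each $z_i$ has a unique
largest entry. Fix such a $z$.

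Take a solution of \eqref{eq:lcp} with support $S$, and let
$B:=\{(i,a):w_{ia}=0\}$. Then $G_{S,B}$ is onto. Hence $|B|\le|S|+1$, and $B=S$ if
$\lambda=1$. The map $G_{S,S}$ is onto as well, so the equations $w_S=0$ define a
line $\ell_S$ in $V_S$.

Suppose first that $B=S$. Then $y>0$ on $S$ and $w>0$ outside $S$, so the nearby
solutions are the nearby points of $\ell_S$ with $\lambda\le1$. If $\lambda=1$,
the restriction of $G_{S,S}$ to $\{\lambda=1\}$ is bijective. So $\lambda$ is not
constant on $\ell_S$, and the solution is an endpoint.

Suppose next that $B=S\cup\{e\}$, so that the solution is a breakpoint. The map
$G_{B,B}$ is onto because $V_S\subset V_B$, and it defines a line $\ell_B$. By
complementarity, every nearby solution lies on $\ell_S$ or on $\ell_B$. Since
$G_{S,B}$ is bijective, $w_e$ is not constant on $\ell_S$ and $y_e$ is not constant
on $\ell_B$. Thus exactly two segments leave the solution, one with $w_e>0$ and
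one with $y_e>0$.

For small $\lambda$, the action with the largest bonus is strictly dominant for
each player, and the solution is unique. For each $\lambda_0>0$, the solutions
with $\lambda\ge\lambda_0$ form a compact set that is a finite union of segments.
By the two cases above, the component that starts at small $\lambda$ is a
polygonal path that ends at $\lambda=1$, and each pivot occurs at a different
breakpoint. The bound follows from Proposition~\ref{prop:rice}(ii) and
Theorem~\ref{thm:dom} applied to the games $\lambda U$.
\end{proof}

The theorem has the following worst-case consequence, in which all randomness is
internal to the algorithm.

\begin{corollary}\label{cor:pivot}
\longthmtitle{Quasi-polynomial pivoting}
Let $\tau:=\eps/(2\log4m)$, and draw $z$ as in Assumption~\ref{ass} conditioned on
$z\in\mathcal H_\eps$. For every bimatrix game $U$, the pivoting method returns an
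exact equilibrium of $U+z$, and hence an $\eps$-well-supported equilibrium of $U$,
after $m^{O(\eps^{-2}\log m\log\log4m)}$ pivots in expectation.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:rect}, the output lies in $\mathcal E_\eps$, and the conditioning
multiplies the bound of Theorem~\ref{thm:pivot} by at most four. By \eqref{eq:L},
$L=O(\eps^{-2}\log^2m\log\log4m)$.
\end{proof}

\begin{rem}
\longthmtitle{Listing all equilibria}
The proof of Theorem~\ref{thm:pivot} shows that, almost surely, each equilibrium
of $U+z$ is the unique solution of a linear system determined by its support. By
Theorem~\ref{thm:count}, with probability at least $1-\delta$ all equilibria are
found by solving at most $(2m)^{2L+\log(1/\delta)}$ such systems. In particular,
this finds an exact equilibrium of maximal welfare in quasi-polynomial time when
$1/\tau$ is polylogarithmic in $m$.
\end{rem}

\subsection{Approximate equilibria for many players}

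For more than two players the path is no longer piecewise linear, and we use the
sampler itself as the algorithm. Here the payoffs and $\eps$ are rational, and we
count bit operations. We write $\langle U,\eps\rangle$ for the length of the
input.

\begin{thm}\label{thm:many}
\longthmtitle{An exponent independent of the number of players}
There is a randomized algorithm that, given any game $U$ and $\eps\in(0,1]$,
always returns an $\eps$-well-supported equilibrium. Its expected running time is
\begin{align*}
N^{O(\eps^{-2}\log m\,\log\log4m)}\cdot\mathrm{poly}(\langle U,\eps\rangle),
\end{align*}
where the implied constants are absolute.
\end{thm}

\begin{proof}
Let $\tau:=\eps/(4\lceil\log_24m\rceil)$. Equilibria always exist, so
Lemma~\ref{lem:rect}, Proposition~\ref{prop:rice}(i), and Theorem~\ref{thm:dom}
give
\begin{align}\label{eq:success}
2^{-n}\le\E\,\#\big(\NE(U+z)\cap\mathcal E_{\eps/2}\big)
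\le\mu_U(\mathcal E_{\eps/2})\le e^{nL}\nu_U(\mathcal E_{\eps/2}).
\end{align}

A \emph{trial} runs the sampler to obtain $x$. It then forms a product empirical
distribution $\hat x$ of $x$ from $K:=8\lceil\eps^{-2}\rceil\lceil\log_24nm\rceil$
fresh samples per player, and tests whether $\hat x\in\mathcal E_\eps$. The
algorithm repeats independent trials until the test succeeds, so its output is
always correct.

By Lemma~\ref{lem:conc}, all the differences $|u_{ia}(\hat x)-u_{ia}(x)|$ are at
most $\eps/4$ with probability at least $1-2nm\,e^{-K\eps^2/8}\ge1/2$. Moreover,
$S(\hat x)\subset S(x)$. On this event, $x\in\mathcal E_{\eps/2}$ implies
$\hat x\in\mathcal E_\eps$. By \eqref{eq:success}, the expected number of trials is
at most
\begin{align*}
2^{n+1}e^{nL}=\exp\big(O(n\,\eps^{-2}\log^2m\,\log\log4m)\big).
\end{align*}
This has the stated form because $N\ge m^n$.

It remains to implement a trial. The weights $W_i$ are used only to draw $T+K$
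slot indices, so they need not be generated. After $W_i$ is integrated out, the
indices follow a P\'olya urn: if slot $l$ occurs $s$ times among the first $t$
indices, it occurs next with probability $(s+1/2)/(t+r_i/2)$. The payoffs at
$x^{(t)}$ and at $\hat x$ are computed exactly from the payoff tables. Rational
rules $q_i$ are obtained by approximating each $e^{u_{ia}/\tau}$ within a factor
$\sqrt2$ and normalizing. All probabilities are then rational, and the $r_i$ have
geometric tails. Hence a trial takes expected time polynomial in
$\langle U,\eps\rangle$ and $1/\eps$. Wald's identity completes the proof, as the
powers of $1/\eps$ are absorbed in the power of $N$.
\end{proof}

\begin{rem}
\longthmtitle{Comparison with exhaustive search}
Let $\eps$ be constant. The first bound in \eqref{eq:BBP} is
$N^{O(\log m+\log n)}$, and Theorem~\ref{thm:many} improves its exponent whenever
$\log m\log\log4m=o(\log n)$. For $m=\lceil\log^2n\rceil$, for instance,
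\eqref{eq:BBP} gives $N^{\Theta(\log n)}$, whereas the new bound is
$N^{O(\log\log n\,\log\log\log n)}$. There is no improvement when
$m\ge n^{\Omega(1)}$. In all regimes, the exponent is within a factor
$O(\log\log4m)$ of that of \cite{LMM} for two players.
\end{rem}

\section{An example with many equilibria}\label{sec:example}

In this section, we show that the power $\tau^{-2}$ and the factor $n$ in
Theorem~\ref{thm:count} cannot be reduced.

\begin{prop}\label{prop:lower}
\longthmtitle{Sharpness of the counting bound}
There is $\tau_0>0$ such that the following holds for every $\tau\le\tau_0$, every
even $n$, and all $m$ that are large enough in terms of $\tau$. Some game $U$ with
payoffs in $\{0,1\}$ satisfies
\begin{align*}
\E\,\#\NE(U+z)\ge2^{nd/2},\qquad d:=\lfloor(24\tau)^{-2}\rfloor.
\end{align*}
\end{prop}

\begin{proof}
It suffices to treat $n=2$. Indeed, for $n/2$ disjoint copies of a bimatrix game,
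the number of equilibria is a product of independent counts.

Let all payoffs be independent and uniform on $\{0,1\}$, and let $r:=d+1$. We
count the equilibria in which both supports have size $r$. The Jacobian of
\eqref{eq:map} splits into two $d\times d$ blocks, one for each payoff matrix. By
\eqref{eq:exact} and symmetry, the count, averaged over $z$ and the game, equals
$\Phi_m^2$, where
\begin{align*}
\Phi_m:=\binom mr\tau^{-d}\,d!\int\E\Big[|\det M|\prod_{a=1}^r
\frac{e^{(Ay)_a/\tau}}{\sum_{b=1}^me^{(Ay)_b/\tau}}\Big]dy.
\end{align*}
Here $y$ ranges over the probability vectors in $\R^r$, the matrix
$A\in\{0,1\}^{m\times r}$ is uniform, and
$M_{ab}:=A_{ab}-A_{ar}-A_{rb}+A_{rr}$ for $a,b\in[d]$. The law of large numbers
for the denominator and Fatou's lemma give
\begin{align}\label{eq:fatou}
\liminf_{m\to\infty}\Phi_m\ge\frac{\tau^{-d}}r\int\E_y|\det M|\,dy.
\end{align}
Under $\E_y$, the entries $A_{ab}$ with $a,b\in[r]$ are independent and equal $1$
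with probability $e^{y_b/\tau}/(1+e^{y_b/\tau})$.

Suppose that $\max_by_b\le\tau$. Then each entry has variance at least
$e/(1+e)^2>1/6$. Condition on row $r$ and column $r$, and expand $\det M$ in the
remaining centered entries. The monomials are orthogonal, and the $d!$ monomials
of degree $d$ have coefficients $\pm1$. Hence $\E_y(\det M)^2\ge d!\,6^{-d}$.
Hadamard's inequality gives $|\det M|\le(2\sqrt d)^d$, and so
$\E_y|\det M|\ge d!\,(12\sqrt d)^{-d}$.

The simplex has volume $1/d!$. The condition $\max_by_b\le\tau$ fails on a fraction
at most $r(1-\tau)^d$ of it, which is below $1/2$ for small $\tau$. The right-hand
side of \eqref{eq:fatou} is therefore at least
$(12\tau\sqrt d)^{-d}/(2r)\ge2^d/(2r)$. For small $\tau$ and large $m$, we get
$\Phi_m^2\ge(2^d/(4r))^2\ge2^d$. Some realization of the game attains at least this
average.
\end{proof}

\section{Conclusion}

We showed that independent Gumbel bonuses leave every game with few equilibria,
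all of them sparse, and we determined the logarithm of the largest expected
number of equilibria up to a factor $O(\log(2/\tau))$. For two players, this gave a
quasi-polynomial smoothed bound for complementary pivoting under noise of small
constant range. For any number of players, it gave a worst-case algorithm for
well-supported equilibria whose exponent depends only on $m$ and $\eps$.

Several points remain open. The factor $\Lambda$ comes from the harmonic sum in
Lemma~\ref{lem:predict}, and we do not know whether it is needed.
Proposition~\ref{prop:lower} concerns the number of equilibria, and gives no lower
bound on the length of the pivoting path. Our algorithms are randomized, and the
analysis uses the explicit form of the Gumbel distribution. Derandomization and
other noise distributions are left for future work.

\appendix

\section{Proofs from Sections~\ref{sec:prelim}, \ref{sec:problem},
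and~\ref{sec:count}}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:conc}]
We use Hoeffding's averaging argument \cite{Hoe}. Index the samples from $x_j$ as
$b_{js}$ with $s\in\mathbb Z_t$. Then
\begin{align*}
h(x^{(t)})=\frac1{t^n}\sum_{\sigma\in\mathbb Z_t^n}H_\sigma,\qquad
H_\sigma:=\frac1t\sum_{s\in\mathbb Z_t}
h(b_{1,\sigma_1+s},\ldots,b_{n,\sigma_n+s}).
\end{align*}
Each $H_\sigma$ is an average of $t$ independent variables in $[0,1]$ with mean
$h(x)$. Hoeffding's lemma gives
$\E e^{\eta(H_\sigma-h(x))}\le e^{\eta^2/(8t)}$, and convexity of the exponential
transfers this bound to the average over $\sigma$. The tail bound follows from
Markov's inequality with $\eta=\pm4ts$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rect}]
Let $x\in\NE(U+z)$ and $x_{ia}>0$. Then
$u_{ia}(x)\ge u_{ib}(x)+z_{ib}-z_{ia}$ for every $b$, which proves the first
claim. For the second, each of the events
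\begin{align*}
z_{ia}>\tau\log4m\qquad\text{and}\qquad z_{ia}<-\tau\log\log4m
\end{align*}
has probability at most $1/(4m)$. So, with probability at least $1/2$, the bonuses
of player $i$ lie in an interval of length at most $2\tau\log4m\le\eps$. These
events are independent across the players.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:jac}]
The tangent vectors of $\Delta_S$ are the arrays $v$ supported on $S$ with
$\sum_av_{ja}=0$ for all $j$. We equip them with the Fisher norm
$\|v\|_x^2:=\sum_{(j,a)\in S}v_{ja}^2/x_{ja}$. In the coordinates $v_{ja}$,
$a\ne a_j$, its Gram matrix is block diagonal with blocks
\begin{align*}
\mathrm{diag}(1/x_{ja})_{a\in S_j\setminus\{a_j\}}
+\mathbf 1\mathbf 1^\top/x_{ja_j}.
\end{align*}
By the matrix determinant lemma and $\sum_ax_{ja}=1$, block $j$ has determinant
$\prod_{a\in S_j}x_{ja}^{-1}$. Therefore
\begin{align*}
J_B(\xi)=|\det\widetilde M|\prod_{(j,a)\in S}x_{ja}^{-1/2},
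\end{align*}
where $\widetilde M$ is the Jacobian matrix of \eqref{eq:map} with respect to a
$\|\cdot\|_x$-orthonormal basis of the tangent space, together with the coordinate
$\lambda$ in case (ii).

Each component of \eqref{eq:map} equals $\lambda h(x)$ for some
$h:[m]^n\to[-1,1]$. For $b\sim x_1\otimes\cdots\otimes x_n$, the derivative of $h$
in the direction $v$ is
\begin{align*}
\E\Big[h(b)\sum_{j=1}^n\frac{v_{jb_j}}{x_{jb_j}}\Big].
\end{align*}
The terms of the sum are independent and centered, so the sum has second moment
$\|v\|_x^2$. By the Cauchy--Schwarz inequality, the derivative is at most
$\|v\|_x$ in absolute value. In case (i), every row of $\widetilde M$ thus has
Euclidean norm at most $1$. In case (ii), there is one more entry $h(x)$, the rows
have norm at most $\sqrt2$, and there are $|S|-n+1\le|S|$ of them. Hadamard's
inequality gives both bounds.
\end{proof}

\end{document}
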